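\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\OK}{\mathcal O_K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\avol}{\widehat{\operatorname{vol}}}

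\begin{document}

\title[Abelian division fields of large level]{Abelian division fields of large level come from complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field. We prove that there is a constant $N_0(F)$ such that, for $N>N_0(F)$, an elliptic curve $E/F$ has an abelian division field $F(E[N])/F$ if and only if $E$ has complex multiplication defined over $F$. For prime levels the constant is effective. We deduce (i) the Frey--Mazur conjecture for CM elliptic curves over every number field, and (ii) a positive answer to Serre's uniformity question for semistable curves over every number field with a real place.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $F$, and let $N\geq 2$. The Galois group of the division field $F(E[N])/F$ is the image of the representation $\rho_{E,N}$ of $\Gal(\overline F/F)$ on $E[N]$. If $\End_F(E)\neq\Z$, then this group is abelian for every $N$. Hamakiotes and Lozano-Robledo \cite{HLR} raise the problem of classifying all $F$, $E$ and $N$ for which it is abelian.

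Over $\Q$, Gonz\'alez-Jim\'enez and Lozano-Robledo \cite{GJLR} showed that only $N=2,3,4,5,6,8$ occur. For a CM curve over $\Q(j(E))$, only $N=2,3,4$ occur \cite{HLR}. Building on work of Larson and Vaintrob \cite{LV}, Allen and Genao \cite{AG} (under GRH) and Kim \cite{Kim} (unconditionally) bounded the prime levels over any field that contains no Hilbert class field of an imaginary quadratic field. These arguments rule out the possible characters of $\rho_{E,p}$. They cannot apply to the remaining fields, such as $\Q(i)$, because there the characters in question are realized by CM curves for every $p$.

In this article we treat all number fields. Our first theorem says that CM is the only source of abelian division fields of large level.

\begin{theorem}\label{main1}
Let $F$ be a number field. There is a constant $N_0(F)$ such that, for every elliptic curve $E/F$ and every $N>N_0(F)$, the extension $F(E[N])/F$ is abelian if and only if $\End_F(E)\neq\Z$. For prime $N$, the constant is effectively computable.
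\end{theorem}

Thus, for large $p$, the image of $\rho_{E,p}$ for a non-CM curve $E/F$ lies in no Cartan subgroup, split or non-split. Our second theorem is the Frey--Mazur conjecture in the case where one of the two curves has CM.

\begin{theorem}\label{main2}
Let $F$ be a number field. There is an effective constant $p_1(F)$ with the following property. Let $E$ and $A$ be elliptic curves over $F$, where $A$ has CM over $\overline F$. If $E[p]\cong A[p]$ as Galois modules for a prime $p>p_1(F)$, then $E$ and $A$ are isogenous over $F$.
\end{theorem}

The third theorem concerns Serre's uniformity question \cite[\S4.3]{Serre}. Over totally real fields, Anni and Siksek \cite{AS} obtained it up to a possible congruence with a CM curve.

\begin{theorem}\label{main3}
Let $S$ be a finite set of primes of a number field $F$. There is an effective constant $p_2(F,S)$ such that, for every non-CM curve $E/F$ that is semistable outside $S$ and every prime $p>p_2(F,S)$:
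\begin{enumerate}
\item $\rho_{E,p}$ is surjective or reducible;
\item $\rho_{E,p}$ is surjective if $F$ contains no Hilbert class field of an imaginary quadratic field, for example if $F$ has a real place.
\end{enumerate}
\end{theorem}

Our constants depend on $F$ and not only on its degree, so we do not settle Serre's question over $\Q$. Turcas \cite{Turcas} has derived a full answer to that question, over all number fields, from the Bombieri--Lang conjecture. As reported in \cite[\S1.4]{Turcas}, Alp\"oge has announced both that conjecture and a full answer to Serre's question, in an archive that omits the proofs. The three theorems above would follow from the announced statements. Our proofs are unconditional and make no use of them.

The idea is as follows. A non-CM curve with abelian $p$-division field gives a point $y$ of large height on $X(p)$, on which Galois acts essentially as it does on a CM point $x$. By theorems of Gross--Zagier and Kolyvagin type \cite{YZZ,Nek}, many Hecke components of $y$ are then proportional to those of $x$. On the other hand, an inequality of Vojta type shows that these components are nearly orthogonal. Vojta's method \cite{Vojta} normally needs two points of large height. Here the small point $x$ is enough, because one auxiliary line bundle sees all $\PSL_2(\F_p)$-translates of $(x,y)$. Gaining from symmetry in this way goes back to Bombieri's equivariant Thue--Siegel principle \cite{Bom}. Rank one factors of modular Jacobians were used, in a different way, by Dogra and Le Fourn \cite{DLF}.

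\subsection{Structure of the paper}
Section \ref{examples} contains examples. In Section \ref{background} we collect results on Hecke correspondences, heights and arithmetic volumes. In Section \ref{vojta} we prove the inequality of Vojta type and two orthogonality statements. Section \ref{primecase} settles the case of prime level. We prove Theorem \ref{main1} in Section \ref{proof1}, and Theorems \ref{main2} and \ref{main3} in Section \ref{proof23}.

\section{Examples}\label{examples}

\begin{itemize}
\item Let $F=\Q(i)$ and $A\colon y^2=x^3-x$. Every division field of $A/F$ is abelian. For $p\equiv3\bmod4$ the image of $\rho_{A,p}$ lies in a non-split Cartan subgroup, so there is no local obstruction to such images over $F$.
\item The non-CM curve $E\colon y^2+y=x^3-x^2-10x-20$ has $\Q(E[5])=\Q(\zeta_5)$. Over $F=\Q(E[N])$ its $N$-division field is trivial, so $N_0$ must depend on $F$.
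\item The curve $X_{\rm ns}^+(11)$ has infinitely many rational points. Each non-CM point gives an elliptic curve whose $11$-division field is abelian over some imaginary quadratic field.
\end{itemize}

\section{Background and Preliminary Results}\label{background}

In Sections \ref{background}--\ref{primecase}, $p$ is a large prime, $\delta=1/100$, and $\eps>0$ is arbitrarily small. Implied constants and constants called $C$ are effective and depend at most on $\eps$ and $F$. The letters $n,n'$ denote positive integers prime to $p$.

Let $X/\Q$ be the compactified moduli curve of elliptic curves with a basis of the $p$-torsion taken up to scalars. The group $\PGL_2(\F_p)$ acts on $X$ over $\Q$. There are two geometric components, both defined over the quadratic subfield $k$ of $\Q(\zeta_p)$ and isomorphic to $X(p)$. Let $g$ be their genus and $G=\PSL_2(\F_p)$ their stabilizer. Put $m=\#G\asymp p^3$, so that $12g\leq m\leq13g$. Let $C_n$ be the Hecke correspondence of cyclic $n$-isogenies that respect the level structure. It is symmetric, commutes with $\PGL_2(\F_p)$, and has degree $\psi(n)=n\prod_{\ell\mid n}(1+1/\ell)$.

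Let $J$ be the Jacobian of $X$. We identify $u\in X(\Qb)$ with the class in $J(\Qb)\otimes\R$ of $u$ minus a cusp on the same component. By the Manin--Drinfeld theorem the choice of cusp is irrelevant, and $\sum_{\gamma\in G}\gamma u=0$. The N\'eron--Tate pairing $\langle\ ,\ \rangle$ is normalized as minus the absolute Arakelov intersection pairing, and $|u|^2=\langle u,u\rangle$. For non-cuspidal $u$ put
\[ H_u=h(j(u))+\log p, \]
where $h$ is the absolute Weil height. Comparison with the Faltings height shows that $H_{u'}\ll H_u$ if $u'\in C_nu$ and $n\leq p^2$.

We have $H^0(X_\CC,\Omega^1)=\bigoplus_f\pi_f$, where $f$ runs over the newforms of weight $2$, level $p$ or $p^2$, and trivial character. Each $\pi_f$ is a representation of $\PGL_2(\F_p)$ of dimension $p-1$, $p$ or $p+1$, whose character is bounded by $2$ away from the identity. We regard the real Hecke algebra as the space of real functions of $f$, with inner product
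\[ (s,t)=\sum_f\omega_fs(f)t(f),\qquad \omega_f=\frac{\dim\pi_f}{2g}\asymp p^{-2}, \]
and norm $\|\cdot\|$. Only $O(p^{1/2+\eps})$ of the $f$ have CM. Let $\TT$ be the ideal of functions vanishing at these forms, and let $\mathbf 1$ be its identity. As an element of $\TT$, $C_n$ means $\mathbf 1C_n$. For divisors $u,v$ define $\nu_{u,v}\in\TT$ by
\[ (t,\nu_{u,v})=\langle tu,v\rangle\qquad\text{for all }t\in\TT. \]
Thus $\omega_f\nu_{u,v}(f)$ is the height pairing of the $f$-components of $u$ and $v$.

\subsection{Hecke correspondences}

\begin{lemma}\label{gram}
The Gram matrix of the elements $C_n/\sqrt{\psi(n)}\in\TT$, for $n\leq p^{9/8}$, differs from the identity by a matrix of operator norm $O(p^{-1/3})$.
\end{lemma}

\begin{proof}
We bound the absolute row sums of the difference. By Deligne's bound the CM forms contribute $O(p^{-3/2+\eps})$ to each entry, so we may compute in the full Hecke algebra.

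Let $1<l\leq p^{9/4}$ be prime to $p$. If $C_l$ exchanges the components, then $(C_l,1)=0$. Otherwise $2g(C_l,1)=2\psi(l)-\operatorname{Fix}(l)$, where $\operatorname{Fix}(l)$ is the intersection number with the diagonal of one component. A branch of $C_l$ through a non-cuspidal point of the diagonal is transversal to it. It comes from a non-integer endomorphism of degree $l$ that is scalar on the $p$-torsion. Its trace $s$ satisfies
\begin{equation}\label{special1}
4l=s^2+p^2r,\qquad r\geq1.
\end{equation}
There are $O(1)$ values of $s$, and $O(r^{1/2+\eps})$ elliptic curves for each. Each of the $m/p$ cusps contributes at most $\sum\min(a,d)$, summed over the factorizations
\begin{equation}\label{special2}
l=ad,\qquad a\equiv d\bmod p.
\end{equation}
So $\operatorname{Fix}(l)\ll g\sqrt l\,p^{-1+\eps}$, and $\operatorname{Fix}(l)=0$ unless \eqref{special1} or \eqref{special2} is soluble.

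Now $C_nC_{n'}=\sum_{e\mid(n,n')}c_eC_{nn'/e^2}$ with $0\leq c_e\leq\psi(e)$, and $c_n=\psi(n)$ if $n=n'$. Hence each entry of the difference is $O(p^{-1+\eps})$. It is $O(p^{9/8-3+\eps})$ unless \eqref{special1} or \eqref{special2} is soluble for $l=nn'$.

Fix $n$. In \eqref{special1} we have $r\ll p^{1/4}$, $n\gg p^{7/8}$ and $s\ll p^{9/8}$. For each $r$, the integer $s$ lies in $O(r^{1/2}p^\eps)$ classes modulo $n$. This gives $O(p^{5/8+\eps})$ values of $n'$. In \eqref{special2} we can write $n=a_1d_1$ and $n'=a_2d_2$ with $a_1a_2\equiv d_1d_2\bmod p$. Summing over the smaller of $a_2,d_2$ gives $O(p^{9/16+\eps})$ values of $n'$. So each row sum is $O(p^{-3/8+\eps})$.
\end{proof}

The next lemma adapts an idea of Clozel and Ullmo \cite{CU}.

\begin{lemma}\label{rigid}
Let $X_1,X_2$ be components of $X$, and let $Z\subset X_1\times X_2$ be a reduced curve that contains no fibre and is stable under the diagonal action of $G$. Suppose that $Z$ has degree $d_1\leq p^{9/8}$ over $X_1$, and is defined over an extension of $k$ of degree at most $p^{3/2}$. Then every component of $Z$ is a curve $C_n$ with $n\leq d_1$.
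\end{lemma}

\begin{proof}
Let $Z'$ be the union of the conjugates of $Z$ over $k$. It has degree $d\leq p^{21/8}$ over $X_1$. By the Eichler--Shimura relation, $C_4=\mathrm{Fr}^2+\mathrm{Ver}^2+1$ on $J$ modulo $2$. This commutes with all homomorphisms defined over $\F_4$, so $C_4$ commutes with the homomorphism induced by $Z'$. Hence
\[ Z'C_4u+C_4Z'u'\sim C_4Z'u+Z'C_4u'\qquad(u,u'\in X_1). \]
Both sides are effective of degree $12d$, while the gonality of $X_2$ is at least $7m/800$ by \cite{Abr}. So the two sides are equal. Taking $u,u'$ general, we see that $Z'$ commutes with $C_4$ as a correspondence, and therefore with every $C_{4^i}$.

For non-cuspidal $u$, the divisors $C_{4^i}u$ equidistribute to the hyperbolic measure \cite{COU}. So $Z'$ and its transpose preserve that measure up to their degrees. Let $\mu_1,\mu_2$ be its two pullbacks to the normalization of a component of $Z'$. It follows that $\phi=\log(\mu_1/\mu_2)$ is bounded. Away from finitely many points, the curvature equation gives $\Delta\phi=2(e^\phi-1)$. Thus $|\phi|$ extends to a subharmonic function on a compact curve, and $\phi=0$. So the component is the image of the graph of an isometry of the upper half plane. This isometry commensurates $\Gamma(p)$, so it lies in $\PGL_2(\Q)$.

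Hence each component of $Z$ parametrizes cyclic isogenies. Their matrix on the $p$-torsion is a non-zero $2\times2$ matrix up to scalars, determined by the component, and $G$ acts on it by conjugation. If the matrix is singular, then its orbit has at least $p+1$ elements and the component has degree at least $p$. If it is invertible and not scalar, then its orbit has at least $p(p-1)/2$ elements. Both contradict $d_1\leq p^{9/8}$, so the matrix is scalar.
\end{proof}

\subsection{Heights}
Local computations take place over a sufficiently large number field. Its absolute values $|\cdot|_w$ extend the usual ones on $\Q$, and $n_w$ is the local degree divided by the global degree. On a component of $X$, put $\bar\xi=m^{-1}j^*\overline{\mathcal O}(1)$, where $\overline{\mathcal O}(1)$ carries the metric that defines $h$. Then $\bar\xi$ is nef of degree $1$, and $\bar\xi^2=0$.

Let $\phi\in S_2(\Gamma(p))$ have Petersson norm $1$, and let $\tau$ lie in the standard fundamental domain, with imaginary part $y$. Then
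\begin{equation}\label{sup}
y|\phi(\tau)|\ll(1+y/p)e^{-2\pi y/p}.
\end{equation}
For $y\leq p$ this is the mean value inequality, since the injectivity radius is bounded below. For $y\geq p$ it follows from the maximum principle at the cusp.

\begin{lemma}\label{discs}
Let $u\in X(\Qb)$ be non-cuspidal. Let $z=\lambda-\lambda_0$ be the local parameter at $u$ given by a branch of the Legendre invariant. Put $r_w=c_w\min(1,|\lambda_0|_w,|\lambda_0-1|_w)$, where $c_w=p^{-4}$ for $w\mid2p\infty$ and $c_w=1$ otherwise. Then $\sum_wn_w\log(1/r_w)\ll H_u$, and the local inverse of $z$ is analytic on $|z|_w<r_w$. Moreover:
\begin{enumerate}
\item on this disc $\log^+|j|_w$ varies by $O(1)$, and it is constant if $w\nmid2\infty$;
\item the image of the disc in $J$ lies in one residue class of the N\'eron model if $w$ is finite, and has diameter $O(p^{-4})$ in the Hodge metric if $w$ is infinite.
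\end{enumerate}
\end{lemma}

\begin{proof}
We must lift the disc through the covering $X(2p)\to X(2)$ of degree $m$, which is \'etale outside $\lambda=0,1,\infty$. This is clear for infinite $w$. For finite $w\nmid2p$, the covering of smooth models is \'etale away from the cusps and tame at the cusps, so the disc lifts. For $w\mid2p$ we use the theorem of Dwork and Robba \cite{DR}: an \'etale covering of degree $m$ of an open $\ell$-adic disc of radius $r$ splits over the concentric disc of radius $r/(m\ell^{1/(\ell-1)})$.

Part (1) follows from the formula for $j$ in terms of $\lambda$. At a finite place the lifted disc is embedded in $X(2p)$, so it lies in a residue disc of a semistable model. This gives (2) there. At an infinite place, (2) follows from \eqref{sup} and Schwarz's lemma.
\end{proof}

Let $\cG_w(u,v)$ be the symmetric Green function of the measure $c_1(\bar\xi)_w$, with mean zero for this measure. For $w\nmid p\infty$ it is the local intersection number on the smooth model, so it is non-negative. For distinct $u,v$ on one component, the Faltings--Hriljac formula reads
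\begin{equation}\label{FH}
\langle u,v\rangle=\frac{h(j(u))+h(j(v))}m-\sum_wn_w\cG_w(u,v).
\end{equation}
We put $\cG_w=0$ for points on different components. We need Mumford's inequality \cite{Mum} with a small error term.

\begin{lemma}\label{mumford}
For distinct non-cuspidal $u,v\in X(\Qb)$,
\[ \langle u,v\rangle\leq C\,\frac{H_u+H_v}g-\sum_{w\nmid p\infty}n_w\cG_w(u,v). \]
\end{lemma}

\begin{proof}
By \eqref{FH}, it suffices to show that $\cG_w\geq-C(\log p)/m$ for $w\mid p\infty$. In each variable $\cG_w$ is superharmonic outside the support $S_w$ of $c_1(\bar\xi)_w$. So it suffices to prove the bound on $S_w\times S_w$.

Let $w$ be infinite, so that $S_w=\{|j|=1\}$. Let $K_s>0$ be the hyperbolic heat kernel of $Y(p)$, and let $\mathcal A\asymp m$ be the area. On $S_w$ we have $K_1(u,u)\ll1$, by comparison with level one. Selberg's eigenvalue bound then gives $|K_s-1/\mathcal A|\ll e^{-3s/16}$ on $S_w\times S_w$ for $s\geq1$. Splitting the integral at $s=20\log p$, we get
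\[ \cG^{\rm hyp}=2\pi\int_0^\infty(K_s-1/\mathcal A)\,ds\geq-C(\log p)/m\quad\text{on }S_w\times S_w. \]
Now $\cG_w(u,v)=\cG^{\rm hyp}(u,v)-U(u)-U(v)+\int U\,c_1(\bar\xi)_w$, where $U$ is the $\cG^{\rm hyp}$-potential of $c_1(\bar\xi)_w$. By $G$-invariance, $U$ is $1/m$ times the corresponding potential of level one. So $U=O(1/m)$ on $S_w$.

Let $w\mid p$. Then $S_w$ consists of the $p+1$ Berkovich points given by the Igusa components, and $G$ permutes them as it permutes $\mathbb P^1(\F_p)$ \cite[Ch.~13]{KM}. So $\cG_w$ takes one value $a_0$ on the diagonal of $S_w\times S_w$ and one value $a_1$ off it, and $a_0+pa_1=0$. Each cusp retracts to the point of $S_w$ fixed by its stabilizer. The zeros of the unit $\phi=\Delta(p\tau)/\Delta(\tau)$ have total order $p(p-1)^2/2$ and retract to one point of $S_w$. Its poles are evenly distributed among the others. Hence the two values of $\log|\phi|_w$ on $S_w$ differ by $(p-1)^2(p+1)(a_0-a_1)/2$. This is at most $12\log p$ in absolute value, because $p^{12}\phi$ and $1/\phi$ are integral over $\Z[j]$. So $a_0,a_1\ll(\log p)/m$.
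\end{proof}

\begin{lemma}\label{heights}
Let $u\in X(\Qb)$ be non-cuspidal. Then:
\begin{enumerate}
\item $|u|^2\ll H_u$;
\item $H_u\ll|\mathbf 1u|^2+\log p$;
\item if $j(u)$ is a root of unity, then $|tu|^2\ll p^\eps\|t\|^2$ for all $t\in\TT$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t$ in the Hecke algebra, $|tu|^2$ is the height of a $G$-invariant nef adelic line bundle $\bar\Theta_t$ of degree $2g\|t\|^2$ on the component of $u$. This bundle descends to the $j$-line, and its height vanishes at the cusps. Therefore
\[ |tu|^2=\frac{2g}m\|t\|^2\sum_wn_w\Phi_w(j(u)),\qquad \Phi_w(j)=\int\log|j-z|_w\,d\mu_w(z), \]
where $\mu_w$ is the image of $c_1(\bar\Theta_t)_w$ on the $j$-line, scaled to have mass $1$.

For $w\nmid p\infty$ we have $\Phi_w=\log^+|j|_w$. Let $w\mid p$. The locus $|j|_w>1$ in $X$ is a disjoint union of open discs, so it has no mass. If $|j(u)|_w\leq1$, then by Lemma \ref{discs} the open disc of radius $p^{-24}$ about $j(u)$ has no mass either. So $\Phi_w=\log^+|j|_w+O(\log p)$.

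Let $w$ be infinite. Then $\Phi_w\leq\log^+|j|+\log2+I$, where $I=\int\log^+|z|\,d\mu_w$. For $t=1$ or $\mathbf 1$, \eqref{sup} shows that $I\ll\log p$ and that $\mu_w$ is at most a constant times the hyperbolic measure. The latter gives $\Phi_w\geq\log^+|j|-C$. This proves (1) and (2).

For (3) we need $I\ll p^\eps$, and we may treat one non-CM Hecke eigenspace of $S_2(\Gamma(p))$ at a time. It has an orthogonal basis of forms $\phi=\sum a_le^{2\pi il\tau/p}$ of the shapes $f(\tau)$ and $f^{[p]}(\tau/p)$. Here $f$ is a non-CM newform of level dividing $p^2$, with character, and $f^{[p]}$ omits the coefficients of index divisible by $p$. Put $D(s)=\sum|a_l|^2l^{-1-s}$. The Rankin--Selberg method gives $\|\phi\|^2\asymp mp^2\operatorname{Res}_{s=1}D$. Hence
\[ \frac mp\int_{1/2}^\infty\!\!\int_0^p y\,\frac{|\phi|^2}{\|\phi\|^2}\,dx\,dy\ll p^\eps\frac{D(1+\eps)}{\operatorname{Res}_{s=1}D}\ll p^{2\eps}, \]
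by Deligne's bound and the effective bound $L(1,\operatorname{ad}f)\gg p^{-\eps}$ of \cite{HL} and its appendix. The sum of $|\phi|^2/\|\phi\|^2$ over the basis defines a $G$-invariant measure, there are $m/p$ cusps, and $\log^+|j|\ll y$. So $I\ll p^{2\eps}$.
\end{proof}

\subsection{Arithmetic volumes}
Let $\bar V$ be an adelic $\Q$-line bundle on a smooth projective surface over $k$, with $V$ big. Write $\bar V(c)$ for $\bar V$ with its archimedean norms multiplied by $e^{-c}$. Let $\mathrm v(c)$ be the volume of the graded linear series spanned by the small sections of the multiples of $\bar V(c)$. We divide arithmetic volumes and intersection numbers by $[k:\Q]$. We use three facts.
\begin{itemize}
\item We have $\avol(\bar V(c))=3\int_{-\infty}^c\mathrm v(c')\,dc'$ \cite{BC}.
\item The function $\avol$ is continuous, and equals $\bar V^3$ if $\bar V$ is nef \cite{Mor}.
\item At a big $\bar V$, the function $\avol$ is differentiable. Its derivative in a nef direction $\bar N$ is a limit of numbers $3\bar A^2\bar N$, where $\bar A$ is nef on a modification of the surface and $\bar V-\bar A$ is pseudo-effective \cite{Chen}, \cite[Theorem 5.4]{BS}.
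\end{itemize}

\begin{lemma}\label{volume}
Suppose that $V$ is nef and big. Suppose also that $\bar W=\bar V+\bar N$ is nef, where $\bar N$ is the pullback of a nef adelic line bundle $\bar N_0$ of positive degree on a curve. Then $\avol(\bar V)\geq\bar V^3$.
\end{lemma}

\begin{proof}
Take $c$ large, and put $\bar L_s=\bar V(c)+s\bar N$ for $0\leq s\leq1$. These bundles are big. Let $\bar A$ be nef with $\bar L_s-\bar A$ pseudo-effective. By the projection formula,
\[ (\bar L_s^2-\bar A^2)\bar N=(\bar L_s-\bar A)(\bar W(c')+\bar A)\bar N\geq0, \]
where $c'=c-(1-s)\bar N_0^2/\deg N_0\geq0$. So $\avol(\bar L_s)-\bar L_s^3$ is non-increasing in $s$. It vanishes at $s=1$, whence $\avol(\bar V(c))\geq\bar V^3+3cV^2$. Finally, $\avol(\bar V(c))\leq\avol(\bar V)+3cV^2$ because $\mathrm v\leq V^2$.
\end{proof}

\section{An inequality of Vojta type}\label{vojta}

Fix components $X_1,X_2$ of $X$, and let $\bar\xi_1,\bar\xi_2$ be the two pullbacks of $\bar\xi$ to $X_1\times X_2$. For homomorphisms $s,s'\colon\operatorname{Jac}X_1\to\operatorname{Jac}X_2$ put $(s,s')=\operatorname{tr}(s^*s'\mid H^1)/2g$. An element $t\in\TT$ has a component $t'$ between these Jacobians. We have $\|t'\|\leq\|t\|$, and $(t',C_n)=(t,C_n)$ whenever $C_n$ maps $X_1$ to $X_2$. Let $\bar P_t$ be the pullback of the canonically metrized Poincar\'e bundle whose height at $(u,v)$ is $\langle tu,v\rangle$. If a curve $Z$ has degrees $d_1,d_2$ over $X_1,X_2$ and induces the homomorphism $s$, then
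\[ \xi_i\cdot Z=d_i,\qquad P_t\cdot Z=2g(t',s),\qquad Z^2=2d_1d_2-2g\|s\|^2. \]

For $\eta\geq5p^{-9/16}$ put
\[ a=\eta g,\qquad b=16/\eta,\qquad B=25/\eta^2\leq p^{9/8},\qquad \bar V=a\bar\xi_1+b\bar\xi_2-\bar P_t. \]
We call $t$ \emph{$\eta$-admissible} if $\|t\|\leq1$ and $(t,C_n)\leq\eta\psi(n)/4$ for all $n\leq B$. In that case $V^2=2ab-2g\|t'\|^2\geq30g$.

Let $u\in X_1(\Qb)$ and $v\in X_2(\Qb)$ be non-cuspidal, with $v$ non-CM and $[k(u,v):k]\leq p^{3/2}$. Let $\alpha,\beta>0$ satisfy
\begin{equation}\label{ab}
\alpha\leq\eta g,\qquad \beta\leq\min(\eta/52,\,5/\eta),\qquad \alpha\beta\leq1/13.
\end{equation}
The arguments below leave room for small perturbations, so we may assume that $t,\eta,\alpha,\beta$ are rational. At each of the $m$ points $(\gamma u,\gamma v)$, $\gamma\in G$, take local parameters $z_1,z_2$ of the two factors and make the weighted blow-up of $(z_1^\alpha,z_2^\beta)$. Let $\cE$ be the resulting exceptional $\Q$-divisor, so that $\cE^2=-m\alpha\beta$. The next lemma plays the role of Dyson's lemma.

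\begin{lemma}\label{nef}
If $t$ is $\eta$-admissible, then $V$ and $V-\cE$ are nef.
\end{lemma}

\begin{proof}
We treat $V-\cE$; the same proof with $\cE=0$ treats $V$. The class is positive on exceptional curves. It is non-negative on strict transforms of fibres, because $\alpha\leq a$, $3\beta\leq b$, and the stabilizer of $u$ in $G$ has order at most $3$.

Let $Z$ be a non-empty, $G$-stable, finite union of curves on whose strict transforms $V-\cE$ is negative. Let $d_1,d_2,s$ be as above, put $R=ad_1+bd_2$, and let $I$ be the intersection number of $\cE$ with the strict transform of $Z$. Then
\begin{equation}\label{negative}
R<2g\|s\|+I.
\end{equation}
At $(u,v)$, let the Puiseux roots $z_1=\phi_i(z_2)$ of $Z$ have orders $r_i$, and put $s_i=\min(1,\alpha r_i/\beta)$. Then $I=m\beta\sum s_i$. The point contributes at least
\[ \sum_{i\neq l}\min(r_i,r_l)\geq\frac\beta\alpha\sum_{i\neq l}s_is_l\geq\frac\beta\alpha\Big(\big(\textstyle\sum s_i\big)^2-\sum s_i\Big) \]
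to the discriminant of $Z\to X_2$. By adjunction, this discriminant has degree $Z^2+(2g-2)d_1$. Summing over the $m$ points gives
\begin{equation}\label{dyson}
2g\|s\|^2+\max\Big(0,\frac{I(I-m\beta)}{m\alpha\beta}\Big)\leq2d_1d_2+2gd_1.
\end{equation}
By \eqref{negative}, either $2g\|s\|\geq R/2$ or $I\geq R/2\geq a/2\geq2m\beta$. Since $m\alpha\beta\leq g$, in both cases the left side of \eqref{dyson} is at least $R^2/8g$. Also $R^2\geq4abd_1d_2=64gd_1d_2$. Hence $3R^2/32g\leq2gd_1$. As $R\geq\eta gd_1$, we obtain $d_1\leq22/\eta^2<B$.

So there are finitely many negative curves, and we may take $Z$ to be their union. It is defined over $k(u,v)$. By Lemma \ref{rigid}, its components are curves $C_n$ with $n\leq B$. But on such a curve the degree of $V-\cE$ is at least
\[ a\psi(n)-2g(t,C_n)-m\beta\psi(n)\geq a\psi(n)/4>0. \]
This is a contradiction.
\end{proof}

\begin{prop}\label{mainineq}
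There is an absolute constant $C_0$ with the following property. Let $t$ be $\eta$-admissible.
\begin{enumerate}
\item We have $\bar P_t^3\geq-C\eta gp^\eps$.
\item Let $u,v,\alpha,\beta$ be as above, and suppose that
\[ \langle tu,v\rangle\geq\Lambda\geq C_0\Big(1+(\alpha+\eta)H_u+\big(\beta+\tfrac1{\eta g}\big)H_v\Big). \]
Then $\bar P_t^3\geq g\Lambda\alpha\beta-C\eta gp^\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
First we expand $\bar V^3$. The term without $\bar P_t$ vanishes because $\bar\xi^2=0$. The term linear in $\bar P_t$ vanishes on averaging over $G$ acting on one factor. By the equidistribution theorem \cite{Yuan}, $\bar\xi_1\bar P_t^2$ is the limit of the self-intersections of $\bar P_t$ on fibres $\{u'\}\times X_2$, where $j(u')$ runs through roots of unity. These self-intersections equal $-|t'u'|^2$. So $\bar\xi_1\bar P_t^2\ll p^\eps$ by Lemma \ref{heights}(3), and likewise for $\bar\xi_2$. Since $b\leq a$,
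\begin{equation}\label{cube}
\bar V^3=-\bar P_t^3+O(\eta gp^\eps).
\end{equation}

For rational $\theta>0$, the function $|\theta t'u'-v'/2\theta|^2$ of $(u',v')$ is the height of a nef adelic line bundle. So Lemma \ref{volume} applies to $\bar V(c)+\theta^2\bar\Theta$ for $c\geq0$, where $\bar\Theta$ has height $|t'u'|^2$. Letting $\theta\to0$ gives
\begin{equation}\label{HS}
\bar V^3+3cV^2\leq3\int_{-\infty}^c\mathrm v(c')\,dc'\qquad(c\geq0).
\end{equation}

Next, $\mathrm v(c)=0$ for $c<0$. Indeed, take a non-zero small section of a multiple of $\bar V(c)$. Choose $u',v'$ with $j(u'),j(v')$ roots of unity, such that the section vanishes nowhere on $Gu'\times\{v'\}$. Then the height for $\bar V(c)$ is non-negative on this set. Its average over the set is $c$, so $c\geq0$. Now \eqref{HS} with $c=0$ gives $\bar V^3\leq0$, which proves (1).

For (2), take a non-zero small section of $e\bar V(\Lambda/2)$, with $e$ sufficiently divisible. Expand it at $(u,v)$ in the parameters of Lemma \ref{discs}. Let $z_1^iz_2^l$ be a monomial that occurs and is minimal for divisibility. Its coefficient is a non-zero element of the fibre of $eV$. By Lemma \ref{discs}(2), on the product of the two discs $\bar P_t$ has a trivialization whose log-norm is constant at finite places. At infinite places it varies by $O(1)$, because $\max_f|t(f)|\ll p$. Cauchy's estimates and the product formula therefore give
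\[ e\Big(\langle tu,v\rangle-\frac{aH_u+bH_v}m\Big)\leq\frac{e\Lambda}2+C(iH_u+lH_v)+Ce\Big(1+\frac{a+b}m\Big). \]
If $C_0$ is large, then $C(iH_u+lH_v)\geq e\Lambda/4$, and hence $i/\alpha+l/\beta\geq e$. The same holds at every $(\gamma u,\gamma v)$, since $t$ commutes with $G$. So our section is a section of $e(V-\cE)$. By Lemma \ref{nef}, $\mathrm v(c)\leq V^2-m\alpha\beta$ for $c\leq\Lambda/2$. Now \eqref{HS} with $c=\Lambda/2$ gives $\bar V^3\leq-\frac32\Lambda m\alpha\beta$, and (2) follows from \eqref{cube}.
\end{proof}

\begin{cor}\label{crude}
If $\|t\|\leq1$, then $|\bar P_t^3|\ll gp^\eps$.
\end{cor}

\begin{proof}
Both $t$ and $-t$ are $6$-admissible, as then $B<1$.
\end{proof}

We now draw two consequences. Put
\[ \kappa=p^{-1/2-\delta}. \]
Call a pair $(u,v)$ of non-CM points \emph{related} if $v\in C_nu$ for some $n$. This $n$ is then unique.

\begin{prop}\label{flat}
Let $u,v$ be non-CM points with $H_u=H_v=H\geq p^{2-\delta}$ and $[k(u,v):k]\leq p^{3/2}$.
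\begin{enumerate}
\item If $(u,v)$ is not related, then $\|\nu_{u,v}\|\ll\kappa H$.
\item If $(u,v)$ is related, then $\|\nu_{u,v}-c\,C_n/\psi(n)\|\ll p^{-1/3}H$ for some $n\leq p^{9/8}$ and some $c$ with $0\leq c\ll H$. If $u=v$, then $n=1$ and $c\gg H$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\eta=\kappa$, $\alpha=\beta=\kappa/52$ and $\Lambda=4C_0\kappa H$. Then $\Lambda\alpha\beta\gg p^{1/2-4\delta}$. By Proposition \ref{mainineq}(2) and Corollary \ref{crude}, we have $(t,\nu_{u,v})\leq\Lambda$ for every $\kappa$-admissible $t$. The polar of the set of such $t$ is the convex hull of the unit ball and the points $4C_n/(\kappa\psi(n))$, $n\leq B$. So
\[ \nu_{u,v}=\sum_{n\leq B}a_nC_n+\nu',\qquad a_n\geq0,\quad\sum a_n\psi(n)\ll H,\quad\|\nu'\|\ll\kappa H. \]
Write the sum as $M_0+M$, where $M_0$ is the term with $v\in C_nu$, or $0$ if there is no such term. Lemma \ref{mumford} gives $(M,\nu_{u,v})\leq CH^2/g$, and Lemma \ref{gram} gives $|(M,M_0)|\ll p^{-1/3}\|M\|\|M_0\|$. Therefore
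\[ \|M\|^2=(M,\nu_{u,v}-\nu'-M_0)\ll H^2/g+\big(\kappa H+p^{-1/3}\|M_0\|\big)\|M\|. \]
Since $\|M_0\|\ll H$, both estimates follow. If $u=v$, then $(\mathbf 1,\nu_{u,u})\gg H$ by Lemma \ref{heights}(2), so $c\gg H$.
\end{proof}

Let $K$ be an imaginary quadratic subfield of $F$. Let $R_1$ and $R_p$ be its ring class fields of conductors $1$ and $p$. Put $\Sigma=\Gal(R_p/K)$ and $r=\#\Sigma\asymp p$. A point $x\in X(\Qb)$ with CM by $\OK$ is defined over $R_p$, and $H_x\ll\log p$.

\begin{prop}\label{ortho}
Let $x$ have CM by $\OK$. Let $v$ be a non-CM point of degree $O(1)$ over $R_p$, with $H=H_v\geq p^{2-\delta}$. Then
\[ \sum_{\sigma\in\Sigma}\|\nu_{\sigma x,v}\|^2\ll p^{-\delta}H. \]
\end{prop}

\begin{proof}
Take $\Lambda=\kappa\sqrt H$, $\eta=p^{-\delta}\kappa^3\sqrt H$, $\alpha=c\Lambda/\log p$ and $\beta=c\Lambda/H$, with $c>0$ a small constant. Then \eqref{ab} holds, as does the lower bound on $\Lambda$ in Proposition \ref{mainineq}(2) for $u=\sigma x$. Moreover,
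\[ \Lambda\alpha\beta\gg\frac{\eta p^\delta}{\log p},\qquad B=\frac{25p^{3+8\delta}}H,\qquad B':=p^\delta B\leq p^{9/8}. \]
Write $\nu_{\sigma x,v}=M_\sigma+\nu_\sigma^\perp$, where $M_\sigma$ is the orthogonal projection to the span of the $C_n$ with $n\leq B$. Suppose that $\|\nu_\sigma^\perp\|\geq\Lambda$, and put $t=\nu_\sigma^\perp/\|\nu_\sigma^\perp\|$. Both $t$ and $-t$ are $\eta$-admissible. Part (2) of Proposition \ref{mainineq} for $t$ then contradicts part (1) for $-t$. Hence
\begin{equation}\label{perp}
\sum_\sigma\|\nu_\sigma^\perp\|^2\leq r\Lambda^2\ll p^{-2\delta}H.
\end{equation}

It remains to bound $\mathcal M=\sum_\sigma\|M_\sigma\|^2$, and we may assume $B\geq1$. By Lemma \ref{mumford} there is $\theta\asymp H/g$ such that $\theta-\langle z,v\rangle\geq0$ for all $z\in C_n\sigma x$ with $n\leq B'$. Put
\[ \iota(n,\sigma)=\sum_{z\in C_n\sigma x}(\theta-\langle z,v\rangle)=\theta\psi(n)-(C_n,\nu_{\sigma x,v})\geq0. \]
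Let $\mathcal I$ and $\mathcal I'$ be the sums of $\iota(n,\sigma)^2/\psi(n)$ over $\sigma\in\Sigma$ and over $n\leq B$ and $B<n\leq B'$, respectively. Note that $r\theta^2\sum_{n\leq B'}\psi(n)\ll p^{1+18\delta}\leq p^{-2\delta}H$. So Lemma \ref{gram} and \eqref{perp} give
\begin{equation}\label{twosums}
\mathcal M\ll\mathcal I+p^{-2\delta}H,\qquad \mathcal I'\ll p^{-2/3}\mathcal M+p^{-2\delta}H.
\end{equation}

Now we use complex multiplication. Let $q\nmid np$ be a prime that splits in $K$, and let $\sigma_q\in\Sigma$ be the Frobenius of a prime above it. Then $\sigma_q\sigma x\in C_q\sigma x$, so the divisor $C_{nq}\sigma x$ contains $C_n\sigma_q\sigma x$. Thus
\[ \iota(nq,\sigma)\geq\iota(n,\sigma_q\sigma). \]
For each $n\leq B$, use this for all such $q$ in $(B'/2n,\,B'/n]$. As $B'/n\geq p^\delta$, the sum of $1/(q+1)$ over these primes is $\gg1/\log p$. Each product $nq$ lies in $(B,B']$ and arises $O(\log p)$ times. Hence $\mathcal I\ll(\log p)^2\mathcal I'$. With \eqref{twosums}, this gives $\mathcal M\ll p^{-2\delta}H(\log p)^2$.
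\end{proof}

\section{Abelian division fields in the prime level case}\label{primecase}

In this section we suppose that $E/F$ has no CM and that $F(E[p])/F$ is abelian. We put $H=h(j(E))+\log p$, and we derive a contradiction for large $p$. We start from the following result.

\begin{theorem}[{\cite[Theorem 1]{LV}}]\label{LVthm}
Let $p$ lie outside an effectively computable finite set depending on $F$. Let $E'/F$ be an elliptic curve such that $E'[p]\otimes\overline\F_p$ has a one-dimensional constituent $\vartheta$. Then one of the following holds:
\begin{enumerate}
\item $\vartheta^{12}=\vartheta_A^{12}$, where $\vartheta_A$ is a constituent of $A[p]\otimes\overline\F_p$ for an elliptic curve $A/F$ with CM by a field $K\subseteq F$;
\item $\vartheta^{12}$ is the sixth power of the cyclotomic character.
\end{enumerate}
\end{theorem}

For large $p$ the determinant of $\rho_{E,p}$ is surjective. So its abelian image lies in a Cartan subgroup $\mathfrak t^\times$, where $\mathfrak t\subset M_2(\F_p)$ is an \'etale quadratic algebra.

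Case (2) cannot occur for $E$ (see also \cite{Kim}). If it did, then over an extension of $\Q_p$ of ramification index $e=O(1)$ the curve would be semistable with scalar image. Ordinary or multiplicative reduction would give $p-1\leq e$. With supersingular reduction, the $p^2-1$ non-zero points of $E[p]$ would lie in the formal group over a field of ramification index at most $e(p-1)$. Their valuations add up to that of $p$, which would give $p+1\leq e$.

So case (1) holds, and $F\supseteq R_1$. Replacing $A$ by a geometrically isogenous curve over $F$ does not change $\vartheta_A^{12}$. We may therefore take for $A$ a curve with CM by $\OK$, chosen once for each of the finitely many possible $K$.

\begin{prop}\label{lowerheight}
We have $H\geq p^{2-\delta}$.
\end{prop}

\begin{proof}
Let $y\in X(\Qb)$ be the point given by $E$ and the basis that defines $\mathfrak t$. Let $Z$ be the sum of all points of $X$ that have CM by an order $\mathcal O\subset K$ of conductor less than $p$, with $\mathcal O/p$ acting as $\mathfrak t$. Then $\deg Z\ll p^3$, and $Z$ is stable under $T=\mathfrak t^\times/\F_p^\times$. Lemmas \ref{mumford} and \ref{heights}(1) give $|Z|^2\ll p^3\log p$ and $|\sum_{\gamma\in T}\gamma y|^2\ll pH$. By the Cauchy--Schwarz inequality,
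\begin{equation}\label{CS}
|\langle Z,y\rangle|\ll p\sqrt{H\log p}.
\end{equation}

Put $Q=p^2/(\log p)^4$. There are $\gg Q/\log p$ primes $\mathfrak q$ of $F$ of prime norm $q\in(Q/2,Q]$. If $j(E)$ reduces to $0$, $1728$ or $\infty$ at half of them, then $H\gg Q$ and we are done. At each of the other primes, a quadratic twist of $E$ has good reduction. Its trace of Frobenius $a_{\mathfrak q}$ satisfies
\begin{equation}\label{congruence}
a_{\mathfrak q}\equiv\zeta\pi+\zeta^{-1}\bar\pi
\end{equation}
modulo a fixed prime above $p$. Here $\zeta^{12}=1$, and $\pi\in\OK$ is the Frobenius of $A$ at $\mathfrak q$.

Suppose that $\zeta\notin K$. The solutions $(\pi,a_{\mathfrak q})$ of \eqref{congruence} form a lattice of index at least $p$ in $\OK\times\Z$. Since $[K(\zeta):\Q]\leq8$, a solution of size at most $p^{1/8}/C$ makes \eqref{congruence} an equality. Two independent equalities would force $\zeta\in K$. So the second minimum of the lattice is $\gg p^{1/8}$, and the number of solutions of size $O(\sqrt Q)$ is
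\[ \ll\sqrt Q+Qp^{-1/8}+Q^{3/2}/p\ll Q/(\log p)^2. \]

Thus $\zeta\in K$ for $\gg Q/\log p$ of our primes. For these, \eqref{congruence} is an equality, because $4\sqrt Q<p$. The reduction is then ordinary, and Frobenius generates an order of $K$ of conductor less than $p$. Frobenius acts on $E[p]$ through $\mathfrak t$, so the canonical lift of the reduction of $y$ is a point of $Z$. This point and $y$ are defined over an unramified extension of $\Q_q$. Hence $\sum_{z\in Z}\cG_w(z,y)\geq\log q$ for all $w\mid\mathfrak q$. Lemma \ref{mumford} now gives $\langle Z,y\rangle\leq CH-Q/C$. Together with \eqref{CS}, this yields $H\gg p^2/(\log p)^9$.
\end{proof}

\subsection{A divisor over the ring class field}
The semisimple modules $E[p]$ and $A[p]$ become isomorphic over an extension $F'/F$ of degree at most $12$. Choose corresponding bases, and let $y,x\in X(\Qb)$ be the resulting points. From now on let $T=(\OK/p)^\times/\F_p^\times\subset\PGL_2(\F_p)$. By the theory of complex multiplication there is a surjection $T\to\Gal(R_p/R_1)$, $\gamma\mapsto\sigma_\gamma$, such that $\sigma_\gamma x=\gamma x$.

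The group of pairs $(\gamma,\sigma)\in T\times\Gal(\Qb/R_1)$ with $\sigma x=\gamma x$ acts on $X(\Qb)$ through $\gamma^{-1}\sigma$. Each element of $\Gal(\Qb/F')$ moves $x$ and $y$ by the same element of $T$. So the orbit of $y$ has $O(1)$ points. Let $D$ be their sum. Then $D$ is defined over $R_p$, the $j$-invariants of its points are conjugates of $j(E)$, and
\begin{equation}\label{aligned}
\sigma_\gamma D=\gamma D\qquad(\gamma\in T).
\end{equation}
Propositions \ref{ortho} and \ref{lowerheight} give
\begin{equation}\label{upper}
\sum_{\sigma\in\Sigma}\|\nu_{\sigma x,D}\|^2\ll p^{-\delta}H.
\end{equation}
We will show that the same sum is $\gg H\log p$.

\subsection{Heegner points}
For a character $\chi$ of $\Sigma$, let $x_{f,\chi}$ and $D_{f,\chi}$ be the $(f,\chi)$-components of $x$ and $D$ in $J(R_p)\otimes\CC$. Call $(f,\chi)$ \emph{good} if the following hold:
\begin{itemize}
\item $f$ is a non-CM newform of level $p^2$;
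\item the character $\gamma\mapsto\chi(\sigma_\gamma)$ of $T$ occurs exactly once in $\pi_f$;
\item the local parameter of $f\times\chi$ at $p$ has no inertia invariants.
\end{itemize}
For each such $f$, the last two conditions exclude $O(1)$ characters. Let $\varpi_f=1/(4\pi\|f\|^2)$ be the Petersson weight of $f$ on $\Gamma_0(p^2)$. Then $\varpi_f\asymp p^{-2}/L(1,\operatorname{ad}f)\ll p^\eps\omega_f$ by \cite{HL}.

\begin{prop}\label{GZK}
Let $(f,\chi)$ be good. Then:
\begin{enumerate}
\item $L(s,f\times\chi)$ has sign $-1$, and $r|x_{f,\chi}|^2\asymp\varpi_fL'(\frac12,f\times\chi)$;
\item $|\langle x_{f,\chi},D_{f,\chi}\rangle|=|x_{f,\chi}|\,|D_{f,\chi}|$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A_f$ be the abelian variety attached to $f$. Let $\phi$ be a vector in the automorphic representation of $f$, viewed as a parametrization $J\to A_f$ with complex coefficients. The formula of Yuan, Zhang and Zhang \cite[Theorem 1.2]{YZZ} says that the height of $\phi(x_{f,\chi})$ is
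\[ c_K\,\frac{L'(\frac12,f\times\chi)}{L(1,\operatorname{ad}f)}\cdot\frac{\phi\circ\phi^\vee}{\operatorname{vol}X}\prod_\ell\alpha_\ell. \]
Here $c_K>0$ depends only on $K$. The factor $\alpha_\ell$ is the integral over $K_\ell^\times/\Q_\ell^\times$ of $\chi_\ell$ times the normalized matrix coefficient of $\phi$, multiplied by the standard ratio of local $L$-factors.

Take for $\phi$ the $T$-eigenvector in $\pi_f$ dual to $\chi$. Then $\alpha_\ell=1$ for $\ell\nmid p\Delta_K$. For $\ell\mid\Delta_K$ the integral is proportional to $1\pm a_\ell(f)/(\ell+1)$, so $\alpha_\ell\asymp1$. At $p$ the integrand equals $1$ on the maximal compact subgroup, which is the whole torus if $p$ is inert. If $p$ splits, then elsewhere on the torus the matrix coefficient factors through a projection of $\phi$ to the invariants of a unipotent subgroup normalized by $T$. These projections vanish by the third condition above. So $\alpha_p\asymp1$. As no $\alpha_\ell$ vanishes, the sign is $-1$ by the Tunnell--Saito criterion \cite[Theorem 1.3]{YZZ}. Since $\operatorname{vol}X\asymp p^3$, we obtain (1).

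For (2) we may assume $x_{f,\chi}\neq0$. Since $f$ has no CM, Nekov\'a\v r's form of Kolyvagin's theorem \cite[Theorem 3.2]{Nek} says that the $(f,\chi)$-part of $A_f(R_p)\otimes\CC$ is one-dimensional. So the $(f,\chi)$-part of $J(R_p)\otimes\CC$ is a single copy of $\pi_f$. By \eqref{aligned}, $x_{f,\chi}$ and $D_{f,\chi}$ lie in the same eigenspace for $T$, and this eigenspace is a line.
\end{proof}

For a function $\Psi$ of $(f,\chi)$, put $\EE[\Psi]=r^{-1}\sum_{\rm good}\varpi_f\Psi(f,\chi)$. Write $\cL(f,\chi)=L'(\frac12,f\times\chi)$ for good pairs.

\begin{lemma}\label{moments}
We have $\EE[\cL^2]\ll p^\eps$ and $\EE[\cL]\gg\log p$. Moreover,
\[ \operatorname{Re}\EE\big[\cL\,\bar\chi(\sigma)\,C_n/\psi(n)\big]\geq-C\qquad\text{for all }\sigma\in\Sigma,\ n\leq p^{9/8}. \]
\end{lemma}

\begin{proof}
For a good pair the conductor is $\Delta_K^2p^4$, the sign is $-1$, and the Euler factor at $p$ is trivial. Let $\lambda_f(n)$ be the normalized Hecke eigenvalues, and let $\chi_K$ be the character of $K$. The functional equation gives
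\begin{gather*}
\cL(f,\chi)=\sum_{(\mathfrak a,p)=1}\frac{\chi(\mathfrak a)\lambda_f(N\mathfrak a)}{\sqrt{N\mathfrak a}}W(N\mathfrak a),\\
W(n)=\frac1{\pi i}\int_{(1)}L^{(p)}(1+2s,\chi_K)\Gamma(1+s)^2\Big(\frac{|\Delta_K|p^2}{4\pi^2n}\Big)^s\frac{ds}{s^2}.
\end{gather*}
We have $W(n)=2L(1,\chi_K)\log(p^2/n)+O(1)$ for $n\leq p^2$, and $W$ decays rapidly beyond $p^2$. Use this series to define $\cL$ for all $\chi$, and for all $f$ in an orthogonal eigenbasis of $S_2(\Gamma_0(p^2))$ with its Petersson weights. The large sieve \cite[Theorem 7.26]{IK} states that
\[ \sum_f\varpi_f\Big|\sum_{n\leq Y}a_n\lambda_f(n)\Big|^2\ll(pY)^\eps\Big(1+\frac Y{p^2}\Big)\sum|a_n|^2. \]
Hence $\sum_f\varpi_f|\cL(f,\chi)|^2\ll p^\eps$ for each $\chi$, which proves the first claim.

The pairs that are not good have total weight $O(p^{-1+\eps})$. Indeed, there are $O(p)$ oldforms, each of weight $O(p^{-2+\eps})$, and each CM form has weight $O(p^{-3/2+\eps})$ by the effective bound $L(1,\operatorname{ad}f)\gg p^{-1/2-\eps}$. By Cauchy--Schwarz, we may include these pairs in the first moments at a cost of $O(p^{-1/2+\eps})$.

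Petersson's formula and Weil's bound \cite[Ch.~14]{IK} give
\[ \sum_f\varpi_f\lambda_f(n)\lambda_f(n')=\delta_{n,n'}+O\big((nn')^{1/2}(n,n')^{1/2}p^{-3+\eps}\big). \]
Also $C_n=\sum_{d^2\mid n}\mu(d)T_{n/d^2}$. Let $\rho_\sigma(n)$ be the number of ideals of norm $n$ with Artin symbol $\sigma$. We obtain
\[ \EE\big[\cL\,\bar\chi(\sigma)\,C_n/\psi(n)\big]=\frac1{\psi(n)}\sum_{d^2\mid n}\mu(d)\rho_\sigma(n/d^2)W(n/d^2)+O(p^{-1/2+\eps}). \]
The sum $\sum\mu(d)\rho_\sigma(n/d^2)$ counts primitive ideals, so it is non-negative. Hence the right side is a non-negative multiple of $\log p$ plus $O(1)$. For $n=1$ and $\sigma=1$ it is $4L(1,\chi_K)\log p+O(1)$.
\end{proof}

We can now conclude.

\begin{theorem}\label{primethm}
Let $F$ be a number field. There is an effective constant $p_0(F)$ such that $F(E[p])/F$ is non-abelian for every non-CM elliptic curve $E/F$ and every prime $p>p_0(F)$.
\end{theorem}

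\begin{proof}
Suppose not, and keep the notation above. Put
\[ \mu_D(f,\chi)=\sum_{\sigma\in\Sigma}\bar\chi(\sigma)\nu_{\sigma D,D}(f)=\frac r{\omega_f}|D_{f,\chi}|^2\geq0. \]
By Parseval's identity on $\Sigma$ and Proposition \ref{GZK},
\begin{equation}\label{parseval}
\sum_\sigma\|\nu_{\sigma x,D}\|^2\geq\sum_{\rm good}\frac r{\omega_f}|\langle x_{f,\chi},D_{f,\chi}\rangle|^2=\sum_{\rm good}|x_{f,\chi}|^2\mu_D\gg\EE[\cL\mu_D].
\end{equation}

Expand $\mu_D$ as a sum over the triples $(\sigma,u,v)$ with $u\in\sigma D$ and $v\in D$. Only $O(1)$ of these triples have $(u,v)$ related. Indeed, given $v$, there is at most one related point above each conjugate of $j(E)$. Moreover, each point lies in $O(1)$ of the divisors $\sigma D$, by \eqref{aligned} and because $T$ acts freely on non-CM points. So Proposition \ref{flat} gives
\[ \mu_D=\sum_{i=1}^{O(1)}c_i\,\bar\chi(\sigma_i)\frac{C_{n_i}}{\psi(n_i)}+\mathcal R,\qquad0\leq c_i\ll H. \]
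The triple $(1,y,y)$ contributes a term with $\sigma_1=1$, $n_1=1$ and $c_1\gg H$. By Parseval's identity and $\varpi_f\ll p^\eps\omega_f$,
\[ \EE[|\mathcal R|^2]\ll p^\eps(r\kappa^2+p^{-2/3})H^2\ll p^{-2\delta+\eps}H^2. \]
Lemma \ref{moments} and Cauchy--Schwarz now give $\EE[\cL\mu_D]\gg H\log p$. For large $p$, \eqref{parseval} then contradicts \eqref{upper}.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{proof1}

If $\End_F(E)\neq\Z$, then all division fields of $E$ are abelian. Conversely, suppose that $\End_F(E)=\Z$ and that $F(E[N])/F$ is abelian. Then $F(E[N'])/F$ is abelian for every divisor $N'$ of $N$. We must bound $N$.

Suppose first that $E$ has no CM. By Theorem \ref{primethm}, every prime $\ell\mid N$ is at most $p_0(F)$. By Arai's theorem \cite{Arai}, there is $e=e(F,\ell)$ such that the $\ell$-adic image of every non-CM curve over $F$ contains $1+\ell^eM_2(\Z_\ell)$. This group is non-abelian modulo $\ell^{2e+1}$, so $N$ is bounded. This is the only ineffective step, and it is not needed for prime $N$.

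Suppose now that $E$ has CM by a field $K\not\subseteq F$. There are finitely many CM $j$-invariants in $F$, and we fix a model for each. Choose two unramified degree one primes of $FK$, of different residue characteristics, at which these models have good reduction. Let $q$ be the norm of one of them, and let $\pi\in\End(E_{\overline F})$ be the Frobenius endomorphism of the model with invariant $j(E)$. Whatever the twist, the twelfth power of a Frobenius element acts as $\pi^{12}$ on the prime-to-$q$ torsion of $E$. An element of $\Gal(\overline F/F)$ that does not fix $K$ conjugates this action to $\bar\pi^{12}$. So the prime-to-$q$ part of $N$ divides $\pi^{12}-\bar\pi^{12}$, which is non-zero because $q$ splits in $K$. The two primes together bound $N$ effectively. \qed

\section{Congruences with CM curves and semistable curves}\label{proof23}

\begin{proof}[Proof of Theorem \ref{main2}]
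Fix a model for each CM $j$-invariant in $F$. Let $F_1/F$ be a finite extension over which all homomorphisms between these models, including their endomorphisms, are defined. Then $F_1$ contains the CM field of $A$, so $F_1(E[p])=F_1(A[p])$ is abelian over $F_1$. By Theorem \ref{primethm}, $E$ has CM once $p>p_0(F_1)$.

Choose an unramified degree one prime of $F_1$ that is good for all the models, and let $\varphi$ be the twelfth power of a Frobenius element. As in Section \ref{proof1}, $\varphi$ acts on $E[p]$ and $A[p]$ through non-integer endomorphisms from a fixed finite set. They have the same degree, and their traces are congruent modulo $p$. For large $p$ the traces are equal. So $E$ and $A$ have the same CM field, and $\Lambda=\Hom(E_{\overline F},A_{\overline F})$ has rank $2$.

Every element of $\Lambda$ commutes with $\varphi$, and $\varphi$ is not scalar modulo a large $p$. So $\Lambda/p\Lambda$ is the whole space of $\varphi$-equivariant maps $E[p]\to A[p]$. In particular it contains a non-zero Galois invariant. Galois acts on $\Lambda$ through a finite subgroup of $\GL_2(\Z)$, whose order divides $24$. So this invariant lifts to $\Lambda$, and we get an isogeny over $F$.
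\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Take $p\geq7$ unramified in $F$ and below no prime of $S$. Suppose that $\rho_{E,p}$ is neither surjective nor reducible. Since $E$ is semistable above $p$, the image lies in the normalizer of a Cartan subgroup, and the associated quadratic character is unramified above $p$ \cite[\S\S1.11, 1.12, 2.2, 2.7]{Serre}. At the other primes outside $S$, inertia acts unipotently. It therefore acts trivially, because the image has order prime to $p$. Let $F_S$ be the compositum of the finitely many extensions of $F$ of degree at most $2$ that are unramified at all finite primes outside $S$. Then $F_S(E[p])/F_S$ is abelian, so $p\leq p_0(F_S)$ by Theorem \ref{primethm}. This proves (1).

For (2), suppose that $\rho_{E,p}$ is reducible and apply Theorem \ref{LVthm}. Its first case would put a Hilbert class field inside $F$. On inertia above $p$, semistability forces $\vartheta$ to be trivial or cyclotomic, so its second case would give $p-1\mid6$. Hence $p$ is bounded.
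\end{proof}

\end{document}
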